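# Singular values of trace functions over finite fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We regard an arbitrary ℓ-adic trace function K(x,y) as a matrix and determine the orders of magnitude of its singular values. They form a staircase whose heights are integral powers of √q and whose widths are integral powers of q. Each step satisfies an equidistribution theorem. The upper bounds and error terms depend only on the complexity of K. This extends the stratification and equidistribution of arithmetic Fourier transforms from commutative groups to all kernels. As applications we obtain square-root bilinear bounds for two-variable trace functions, Tao's algebraic regularity lemma with the optimal exponent, and a Weil bound for representations of finite groups of Lie type.

## 1. Introduction

Let k be a finite field with q elements and characteristic p. Let $k_n$ be its extension of degree n, and put $q_n=q^n$. Fix $\ell\ne p$ and an isomorphism $\overline{\mathbf Q}_\ell\simeq\mathbf C$.

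A *trace function* on a variety X over k is the family of functions $f_n:X(k_n)\to\mathbf C$ given by the Frobenius traces of a mixed ℓ-adic complex with integral weights. A trace function K on $X\times Y$ is called a *kernel*. It gives matrices $K_n$, with singular values $s_1(K_n)\ge s_2(K_n)\ge\cdots$, extended by zeros. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the $\ell^2$ or Hilbert–Schmidt norm, always for counting measure.

Varieties are embedded in projective spaces. A constant is *uniform* if it depends only on the embedding dimensions and on the complexities of the data in Sawin's sense [SFFK]. In particular it is independent of q, p and ℓ.

### Previous results

Suppose $K(x,y)=t(xy^{-1})$ on a connected commutative algebraic group. The eigenvalues are then the sums $\sum_x t(x)\chi(x)$. Forey, Fresán and Kowalski [FFK] proved stratification and equidistribution theorems for these sums, extending work of Deligne [D2], Katz–Laumon [KL] and Katz [Ka]. Zurbuchen [Z] obtained equidistribution of conjugacy classes on every such group. These general results concern a fixed sheaf as $n\to\infty$. Bah and Shuddhodan [BS] recently proved uniform versions for $\mathbf G_m^d$. Uniformity for all groups, and a theory for noncommutative groups, are Problem 1 and Question 5 of [FFK, Ch. 12].

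Without a group structure, the general tool has been Cauchy–Schwarz, which loses half the expected saving. For a $q\times q$ matrix such as $\chi(f(x,y))$ it gives $q^{3/4}$; see for example [KYY]. For definable graphs it gives Tao's algebraic regularity lemma with error $q^{-1/4}$ [T, PS]. Tao raised the possibility of $q^{-1/2}$ [T, Example 7]. To my knowledge, sharp bounds were known only for families with additional structure, such as those in [LM].

### Main theorems

Let K be any kernel.

**Theorem A.** *Let w be an integer. If $\|K_n\|=o(q_n^{(w+1)/2})$ as $n\to\infty$, then $\|K_n\|\le Cq_n^{w/2}$ for every $n\ge1$, with C uniform.*

**Theorem B.** *There is a unique sequence $\sigma_0\ge\sigma_1\ge\cdots$ in $\mathbf Z\cup\{-\infty\}$ with the following properties.*

*(a) There is a uniform C such that, for all $n\ge1$, we have $\|K_n\|\le Cq_n^{\sigma_0/2}$ and*
$$s_i(K_n)\le Cq_n^{\sigma_j/2}\qquad(j\ge1,\ i>Cq_n^{j-1}).$$

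*(b) For each j there is $\varepsilon>0$ such that, for a set of n of positive lower density,*
$$s_i(K_n)\ge\varepsilon q_n^{\sigma_j/2}\qquad(i\le\lceil\varepsilon q_n^j\rceil).$$

If $\|K_n\|_2^2=O(q_n^w)$, then (b) gives $\sigma_j\le w-j$. So all but $O(q_n^{j-1})$ singular values are $O(q_n^{(w-j)/2})$.

**Theorem C.** *Suppose $\sigma_j>\sigma_{j+1}$. For a sufficiently large uniform C, put $t_{i,n}=\min(C,q_n^{-\sigma_j/2}s_i(K_n))$. For each $m\ge1$ there are finitely many numbers α of modulus one, and integers $e_\alpha$, such that for all $n\ge1$,*
$$q_n^{-j}\sum_{i\le Cq_n^j}t_{i,n}^{2m}=\sum_\alpha e_\alpha\alpha^n+O(q_n^{-1/2}).\tag{1}$$
*For given m the implied constant is uniform. There is a nonzero finite measure μ on $(0,C]$, with $\int t^{2m}d\mu\in\mathbf Z$ for $m\ge1$, such that for all $\varphi\in C_c(0,\infty)$,*
$$\lim_{N\to\infty}\frac1N\sum_{n\le N}q_n^{-j}\sum_i\varphi\big(q_n^{-\sigma_j/2}s_i(K_n)\big)=\int\varphi\,d\mu .$$

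For any algebraic group G, the singular values of $t(xy^{-1})$ are those of the Fourier coefficients $\sum_g t(g)\pi(g)$, each repeated $\dim\pi$ times. Theorems B and C therefore answer Question 5 of [FFK] at the level of singular values. The function t need not be conjugation invariant.

### Consequences

**Corollary 1 (bilinear forms).** *Let $\mathcal F$ be a geometrically irreducible lisse sheaf, pure of weight 0, on a dense open subset of $\mathbf A^a\times\mathbf A^b$, extended by zero. Suppose that it is not geometrically an external product on any dense open subset. Then for all complex vectors α and β,*
$$\Big|\sum_{x\in k^a,\,y\in k^b}\alpha_x\beta_y\,t_{\mathcal F}(x,y)\Big|\le Cq^{(a+b-1)/2}\|\alpha\|_2\|\beta\|_2,$$
*with C uniform.*

For example, let $f,g\in k[x,y]$ with $f\ne0$ and $\deg g<p$. Let χ be a multiplicative character and ψ a nontrivial additive character. Suppose that g is not of the form $g_1(x)+g_2(y)$, or that f has an absolutely irreducible factor involving both variables whose multiplicity is not divisible by the order of χ. Then the matrix $\chi(f(x,y))\psi(g(x,y))$ has norm $O(\sqrt q)$, with a constant depending only on the degrees. Its Hilbert–Schmidt norm shows that this is optimal.

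**Corollary 2 (sharp algebraic regularity).** *For every M there is C with the following property. Let V, W and $E\subset V\times W$ be definable sets of complexity at most M over any finite field k, with V and W nonempty. There are partitions $V=\bigsqcup V_i$ and $W=\bigsqcup W_j$ into definable sets of complexity at most C, with $|V_i|\ge|V|/C$ and $|W_j|\ge|W|/C$, such that for all $A\subset V_i$ and $B\subset W_j$,*
$$\big|\,|E\cap(A\times B)|-d_{ij}|A||B|\,\big|\le Cq^{-1/2}\sqrt{|A||B||V||W|}.$$
*Here $d_{ij}$ is the density of E in $V_i\times W_j$.*

The complexity of a definable set is the length of a defining formula, as in [T]. Paley graphs show that the exponent $1/2$ is optimal.

**Corollary 3 (noncommutative Weil bound).** *Let G be a simply connected semisimple group over k. Let $V\subset G$ be geometrically irreducible of dimension r, and not contained in a coset of a proper closed subgroup of $G_{\bar k}$. For every nontrivial irreducible unitary representation π of $G(k)$,*
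$$\Big\|\sum_{g\in V(k)}\pi(g)\Big\|\le Cq^{r-1/2},$$
*with C uniform.*

When V is a curve, the resulting Cayley graphs are Ramanujan up to a constant factor.

**Corollary 4 (commutative groups).** *Let G be a connected commutative group of dimension d over k, and let M be a perverse sheaf on G.*

*(i) We have $\sum_{\chi}\dim H^i_c(G_{\bar k},M\otimes\mathcal L_\chi)\le Cq^{d-i}$ with C uniform, where χ runs over the characters of $G(k)$.*

*(ii) Let $(k,G,M)$ run through a sequence of bounded complexity with $q\to\infty$. Suppose that each M is arithmetically semisimple and pure of weight 0, and that its arithmetic and geometric Tannakian groups coincide and are conjugate to a fixed $\mathbf G\subset\mathrm{GL}_r$. Then the sums $\sum_{x\in G(k)}t_M(x)\chi(x)$ become distributed like the trace of a Haar-random element of a maximal compact subgroup of $\mathbf G(\mathbf C)$.*

Part (ii) allows the characteristic to vary. It concerns the sums, and we do not prove the finer statement about conjugacy classes.

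### Method

Theorem A combines the trace method with the integrality of weights and the linearity of Sawin's estimates. For Theorems B and C, we measure a kernel by the growth of its complexity under partial Frobenius. This is suggested by Drinfeld's lemma and shtukas. The resulting filtration behaves like Lusztig's filtration of a Hecke algebra by cells. The positivity argument in Step 3 of §6 is modelled on his treatment of distinguished involutions [L].

## 2. Weights and size

Projective N-space is a union of $N+1$ affine cells. Normalizing the first nonzero coordinate to be 1 embeds these disjointly in $\mathbf A^{N+1}$. Restricting to the cells and extending by zero only adds zero rows and columns to our matrices. It multiplies complexities by a uniform factor. We may therefore assume that the underlying varieties of all kernels are affine spaces.

In §§2–7, constants implied by $\ll$ are uniform. The symbols O and o refer to $n\to\infty$ with all data fixed.

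A *constituent* of a complex is a Jordan–Hölder factor of one of its perverse cohomology sheaves. The complexity $c(M)$ is the largest sum of compactly supported Betti numbers of M on a generic linear subspace, of any dimension. We use the following facts [SFFK, §6], [FFK, §1.2].

* **(c1)** Complexity is a geometric invariant. It is invariant under shifts and subadditive in triangles, and $c(M^{\oplus r})=r\,c(M)$. A simple perverse sheaf has complexity at least the degree of its support.
* **(c2)** The complexities of $M\otimes N$, $M\boxtimes N$ and $R\mathcal Hom(M,N)$ are $\ll c(M)c(N)$. Those of $f^*M$, $f_!M$, $f_*M$ and the Verdier dual $\mathbb DM$ are $\ll c(M)$. The constants depend only on the embedding dimensions and on the number and degrees of the equations of the varieties and maps.
* **(c3)** The complexities of the constituents of M, counted with multiplicity, have sum $\ll c(M)$, with the same dependence.

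Simple mixed perverse sheaves are pure [BBD, 5.3.4]. If Z is one of weight 0, then $\mathbb DZ$ has the complex conjugate trace function, by a theorem of Gabber [FFK, App. A]. We use the same letter for a sheaf and its trace function.

Write $(f,g)$ for the Cesàro mean over n of $\langle f_n,g_n\rangle=\sum_x f_n(x)\overline{g_n(x)}$.

**Lemma 2.1.** *If Z and Z′ are simple perverse sheaves over k of weight 0, then $\|Z_n\|_2=O(1)$ and $(Z,Z')=\delta_{Z,Z'}$.*

*Proof.* The group $H^i_c(Z\otimes\mathbb DZ')$ is dual to $\mathrm{Ext}^{-i}_{\bar k}(Z,Z')$. It vanishes for $i>0$ and has weights at most i [D2]. Thus, up to $O(q_n^{-1/2})$, the product $\langle Z_n,Z'_n\rangle$ is the trace of $\mathrm{Frob}^n$ on $\mathrm{Hom}_{\bar k}(Z,Z')^\vee$.

Over a finite extension both sheaves are sums of geometrically simple ones [BBD, 5.3.9]. Hence Frobenius acts semisimply on this space, with eigenvalues of modulus one. The mean is the dimension of the invariants, which is $\dim\mathrm{Hom}_k(Z,Z')$. ∎

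The group $R(X)$ of trace functions is therefore free on the simple mixed perverse sheaves. For $f=\sum a_ZZ\in R(X)\otimes\mathbf C$, define the *weight* and the *size* by
$$\operatorname{wt}f=\max\{\operatorname{wt}Z:a_Z\ne0\},\qquad c(f)=\sum|a_Z|\,c(Z).$$
Let $R_{\le w}$ be the group of elements of weight at most w. By Lemma 2.1,
$$\text{if }\operatorname{wt}f=w,\text{ then }q_n^{-w}\|f_n\|_2^2\text{ is bounded and has positive mean.}\tag{2}$$

Let v be the scalar trace function $v_n=-q_n^{1/2}$. Multiplication by v permutes the basis up to sign, preserves size, and raises weights by one.

The matrix product of kernels is induced by $M\circ N=\mathrm{pr}_{13!}(\mathrm{pr}_{12}^*M\otimes\mathrm{pr}_{23}^*N)$. The adjoint $A^*$ of a kernel is again a kernel. By (c2) and (c3),
$$c(AB)\ll c(A)c(B),\qquad c(A^*)\ll c(A),\qquad |f_n(x)|\ll c(f)\,q_n^{(\operatorname{wt}f)/2}.\tag{3}$$
These constants depend only on the dimensions. The last bound holds because the stalks of a perverse sheaf lie in degrees $\le0$.

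## 3. The operator norm

The next proposition contains Theorem A.

**Proposition 3.1.** *Let $A\in R(\mathbf A^a\times\mathbf A^b)\otimes\mathbf C$ and $w\in\mathbf Z$. There is $C=C(a,b)$ such that:*

*(i) If A and $A^*$ raise the weight of every trace function by at most w, then $\|A_1\|\le C\,c(A)\,q^{w/2}$.*

*(ii) If $\|A_n\|=o(q_n^{(w+1)/2})$, then $\|A_n\|\le C\,c(A)\,q_n^{w/2}$ for all $n\ge1$.*

*Proof.* (i) For $x\in k^a$, the function $\delta_x$ has weight 0 and size 1. So $(AA^*)^m\delta_x$ has weight at most $2mw$. By (3) it has size at most $(C_1c(A))^{2m}$, with $C_1=C_1(a,b)$. Evaluating at x and summing over x gives
$$\|A_1\|^{2m}\le\operatorname{tr}(A_1A_1^*)^m\ll q^a\,(C_1c(A))^{2m}q^{mw}.$$
Take $2m$-th roots and let $m\to\infty$.

(ii) If f has weight u, then $\|A_nf_n\|_2=o(q_n^{(u+w+1)/2})$. Weights are integers, so (2) gives $\operatorname{wt}(Af)\le u+w$. The same holds for $A^*$, and (i) gives the case $n=1$. Base change to $k_n$ preserves the hypothesis. By (c3) it multiplies the size by at most a constant depending on a and b. This gives the bound for every n. ∎

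Let $\operatorname{op}A$ be the least integer w with $\|A_n\|=O(q_n^{w/2})$, and put $\operatorname{op}0=-\infty$. The usual norm inequalities and (2) give
$$\operatorname{op}A\le\operatorname{wt}A,\qquad \operatorname{op}(AB)\le\operatorname{op}A+\operatorname{op}B,\qquad\operatorname{wt}(AB)\le\operatorname{op}A+\operatorname{wt}B.\tag{4}$$

## 4. Two lemmas on partial Frobenius

Let F denote the q-power Frobenius endomorphism of a variety over k.

### Cohomology along the graph of Frobenius

In this subsection we work over $\bar k$. Let $Q>1$ be a power of p, and let S be an affine space. For a complex M on $\mathbf A^b\times\mathbf A^b\times S$, put
$$\operatorname{Sh}_QM=\mathrm{pr}_{S!}\,\gamma^*M,\qquad\gamma(y,s)=(y,y^Q,s).$$
For any complex M put
$$|M|_Q=\sum_iQ^i\sum_Z c(Z),$$
where Z runs over the Jordan–Hölder factors of ${}^pH^i(M)$.

**Lemma 4.1.** *We have $|\operatorname{Sh}_QM|_Q\ll|M|_Q$, with a constant depending only on b and $\dim S$.*

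*Proof.* We can integrate one coordinate at a time, so we may assume $b=1$. The quantity $|\cdot|_Q$ is subadditive in triangles and is multiplied by Q under the shift $[-1]$. So we may assume that M is simple perverse.

Let $\Gamma\subset\mathbf A^2$ be the curve $y'=y^Q$. Its constant sheaf has complexity at most Q. By the projection formula and (c2), we have $c(\operatorname{Sh}_QM)\ll Q\,c(M)$. Hence perverse degrees $\le-1$ contribute $\ll c(M)$. Degrees $>1$ do not occur. It remains to treat degrees 0 and 1.

We use the following fact [BBD, 4.2.6]. If N is perverse on $\mathbf A^1\times S$, then $\mathrm{pr}_{S!}N$ lies in perverse degrees $\le1$. Moreover, for $P={}^pH^1(\mathrm{pr}_{S!}N)$ there is a surjection
$$N\to\mathrm{pr}_S^*P[1].\tag{5}$$

*Case 1: M is not supported on $\Gamma\times S$.* This subvariety is a principal divisor and M is simple, so $\gamma^*M=N[1]$ with N perverse. Then ${}^pH^1(\operatorname{Sh}_QM)=0$ and ${}^pH^0(\operatorname{Sh}_QM)=P$.

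Let N′ be the kernel of (5). Choose $y\in\bar k$ such that no constituent of N′ is supported on $\{y\}\times S$. Then ${}^pH^0(N'|_{\{y\}\times S})=0$. Restricting (5) shows that P is a quotient of
$${}^pH^{-1}(N|_{\{y\}\times S})={}^pH^{-2}(M|_{\{(y,y^Q)\}\times S}).$$
By (c2) and (c3), its constituents have total complexity $\ll c(M)$.

*Case 2: $M=\gamma_*N$.* Then $\operatorname{Sh}_QM$ is the direct image with compact support of M on S. It has complexity $\ll c(M)$, which settles degree 0.

If $P\ne0$, then (5) is an isomorphism because N is simple. So P is simple and $M=\overline{\mathbf Q}_{\ell,\Gamma}[1]\boxtimes P$. The diagonal of $\mathbf A^2$ meets Γ in Q points. Restricting M to the diagonal and pushing forward to S therefore gives $P^{\oplus Q}[1]$. Hence $Q\,c(P)\ll c(M)$, which settles degree 1. ∎

### A bound for the rank

**Lemma 4.2.** *Let M be a complex on $\mathbf A^a\times\mathbf A^b$ over k, and put $M'=(1\times F)^*M$. Then the matrix $M_1$ has rank at most $C\,c(M')$, where C depends only on a, b and $c(M)$.*

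*Proof.* Here "bounded" means bounded in terms of a, b and $c(M)$.

*Step 1: passing to an abelian variety.* Take an elliptic curve over k in Weierstrass form, and its quadratic twist. Every element of k is the x-coordinate of a rational point on one of them. Consider the $2^b$ products W of b such curves. Pull M back along the x-coordinates and extend by zero to $\mathbf A^a\times W$. This operation commutes with $(1\times F)^*$ and multiplies complexities by a bounded factor. Every column of $M_1$ occurs in one of the resulting matrices.

It therefore suffices to treat a complex M on $X\times W$, where $X\subset\mathbf A^a$ is closed of bounded degree. We use induction on $\dim X$.

*Step 2: duality over an open set.* Let $\rho:X\times W\to X$ be the projection, and put $M^\dagger=R\mathcal Hom(M,\rho^!\overline{\mathbf Q}_\ell)$. On $X\times W\times W$ there is a natural map
$$\theta:\mathrm{pr}_1^*M^\dagger\otimes\mathrm{pr}_2^*M\to R\mathcal Hom(\mathrm{pr}_1^*M,\mathrm{pr}_2^!M),$$
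where the $\mathrm{pr}_i$ are the projections to $X\times W$. It is an isomorphism over a dense open subset of X. This follows from generic local acyclicity [D1, 2.13] and [LZ, §2.1], applied to the reduction of an integral model of M.

The cone of θ has bounded complexity. By (c1) and (c3), its support has bounded degree. The image $X_1\subset X$ of this support is thus closed, nowhere dense, defined over k and of bounded degree. The rows indexed by $X_1(k)$ are handled by induction.

Over $U=X\setminus X_1$, the invertibility of θ says that M is dualizable in the category of cohomological correspondences over U. Base change and proper direct image preserve duals. These statements are in [LZ, §§1.1, 1.3, 2.2, 2.5]. Their proofs use only the six operations, so they hold with $\overline{\mathbf Q}_\ell$-coefficients. Also, θ remains invertible when M is twisted by a rank one local system $\mathcal L$ on W. We obtain two facts.

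* The restriction of $M^\dagger$ to $\{x\}\times W$ is $\mathbb DM_x$, compatibly with evaluation.
* The complexes $\rho_*(M\otimes\mathcal L)$ and $\rho_*(M^\dagger\otimes\mathcal L^{-1})$ are dual objects of the tensor category $D^b_c(U)$. At each point, their duality is Verdier duality on W.

*Step 3: factoring the matrix.* Put
$$V=H^0\big((U\times W)_{\bar k},\,M'\otimes M^\dagger\big).$$
By (c2), its dimension is at most a bounded multiple of $c(M')$.

For $x\in U(k)$, define a linear form $\lambda_x$ on V as the composite
$$V\to H^0(W_{\bar k},F^*M_x\otimes\mathbb DM_x)\to H^0(W_{\bar k},M_x\otimes\mathbb DM_x)\to\overline{\mathbf Q}_\ell .$$
The maps are restriction, the Frobenius isomorphism $F^*M_x\to M_x$, and evaluation followed by the trace map.

For a character χ of $W(k)$, let $\mathcal L_\chi$ be its Lang sheaf. Start with the coevaluation class in
$$H^0\big(U_{\bar k},\ \rho_*(M\otimes\mathcal L_\chi)\otimes\rho_*(M^\dagger\otimes\mathcal L_\chi^{-1})\big).$$
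On the first factor, apply pullback by $1\times F$ and the Frobenius isomorphism $F^*\mathcal L_\chi\to\mathcal L_\chi$. Then take the cup product. This gives a class $b_\chi\in V$.

At x, the coevaluation class restricts to the coevaluation of $H^*(W_{\bar k},M_x\otimes\mathcal L_\chi)$. Pullback by F, followed by the two Frobenius isomorphisms, is the Frobenius of this space. The trace formula gives
$$\lambda_x(b_\chi)=\sum_i(-1)^i\operatorname{Tr}\big(\mathrm{Frob}\mid H^i(W_{\bar k},M_x\otimes\mathcal L_\chi)\big)=\sum_{y\in W(k)}M_1(x,y)\chi(y).$$
The character table of $W(k)$ is invertible. So the rows indexed by $U(k)$ have rank at most $\dim V$. ∎

## 5. The level of a kernel

For a complex M on $X\times Y$, put
$$\kappa_n(M)=c\big((1\times F^n)^*M\big)+c\big((F^n\times1)^*M\big).$$
The *level* of a simple perverse sheaf Z is the least integer j with $\kappa_n(Z)=O(q_n^j)$. It is nonnegative by (c1). Let $I_j$ be the group of kernels spanned by the simple perverse sheaves of level at most j. Thus $I_{-1}=0$.

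**Proposition 5.1.**

*(i) The groups $I_j$ are stable under adjoints, and under left and right multiplication by arbitrary kernels.*

*(ii) If M and N are perverse over k, every constituent Z of ${}^pH^{-i}(M\circ N)$ satisfies $\kappa_n(Z)\ll c(M)c(N)\,q_n^i$.*

*(iii) If Z is simple of level j on $X\times X$, and Δ is the diagonal, then $H^i_c(X_{\bar k},\Delta^*Z)=0$ for $i>j$.*

*(iv) If $A\in I_j$, then $\operatorname{rank}A_n=O(q_n^j)$.*

*Proof.* Partial Frobenius maps are universal homeomorphisms. Over $\bar k$, their pullbacks are therefore t-exact equivalences commuting with $\mathbb D$. This gives stability under adjoints.

Write $M^{(n)}=(1\times F^n)^*M$. We have
$$(M\circ N)^{(n)}\simeq M\circ N^{(n)}\simeq M^{(n)}\circ N.\tag{6}$$
The first isomorphism is base change. For the second, substitute $F^ny$ for the middle variable y and use $(F^n\times F^n)^*N\simeq N$. The other partial Frobenius satisfies the symmetric identities. Now (c2) and (c3) give (i).

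The last term of (6) is $\operatorname{Sh}_{q_n}$ of the perverse sheaf $M\boxtimes N$, taken in the two middle variables. So Lemma 4.1 gives (ii).

For (iii), the isomorphism $(F^n\times F^n)^*Z\simeq Z$ gives
$$R\Gamma_c(X_{\bar k},\Delta^*Z)\simeq\operatorname{Sh}_{q_n}\big((F^n\times1)^*Z\big).$$
Lemma 4.1 yields $q_n^i\dim H^i_c(X_{\bar k},\Delta^*Z)=O(q_n^j)$. Let $n\to\infty$.

Part (iv) is Lemma 4.2 over $k_n$. ∎

Applying (ii) with N the shifted constant sheaf on the diagonal shows that levels on $X\times Y$ are at most $\dim Y$.

If M and N are perverse of weight 0, then ${}^pH^{-i}(M\circ N)$ has weights at most $-i$ [BBD, 5.4.1]. By (ii), a constituent of level at least j can occur only for $i\ge j$. Therefore, for all kernels A and B,
$$AB\in I_{j-1}+R_{\le\operatorname{wt}A+\operatorname{wt}B-j}.\tag{7}$$
The groups $I_j$ and $R_{\le w}$ are spanned by subsets of the basis. We always split an element of such a sum along the basis, so that sizes and weights do not increase.

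**The product ⋆.** Let $J_j$ be the span of the simple kernels of weight 0 and level exactly j. Let $[A]_j$ be the component of A in $J_j$. For $A,B\in J_j$ define
$$A\star B=[v^jAB]_j .$$

*The structure constants of ⋆ are nonnegative integers.* Indeed, a constituent of level j and weight $-j$ can occur only in perverse degree $-j$. Its sign $(-1)^j$ cancels the sign of $v^j$.

By (7) and Proposition 5.1(i), if A and B lie in $I_j\cap(I_{j-1}+R_{\le0})$, then so does $v^jAB$, and
$$[v^jAB]_j=[A]_j\star[B]_j.\tag{8}$$

**The trace τ.** For a simple $Z\in J_j$ on $X\times X$, put $\tau_n(Z)=\sum\alpha^n$, where $q^{j/2}\alpha$ runs over the Frobenius eigenvalues of weight j on $H^j_c(X_{\bar k},\Delta^*Z)$. Its Cesàro mean $\tau(Z)$ is a nonnegative integer. Extend $\tau_n$ and τ linearly.

Proposition 5.1(iii) and Deligne's bound on weights give, for every $A\in I_j\cap R_{\le0}$ on $X\times X$,
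$$\big|v_n^{-j}\operatorname{tr}A_n-\tau_n([A]_j)\big|\ll c(A)\,q_n^{-1/2}.\tag{9}$$

## 6. Removing the large singular values

**Proposition 6.1.** *Let $j\ge0$ and $N\ge1$. Let $\mathcal A$ be a finite family of kernels of weight $\le0$, all with first variable in X. There is $E\in I_{j-1}$ on $X\times X$ such that*

* *$\operatorname{op}(1-E)\le0$;*
* *$\operatorname{op}((1-E)A)\le-j$ for all $A\in\mathcal A$;*
* *$\operatorname{op}((1-E)A)\le-N$ for all $A\in\mathcal A\cap I_{j-1}$.*

*The size of E is bounded in terms of j, N, the dimensions and $\sum_{A\in\mathcal A}c(A)$.*

**Proposition 6.2.** *If $A\in I_j$, then $\operatorname{rank}A_n\le Cq_n^j$ for all n, where C depends only on $c(A)$ and the dimensions.*

*Proof of both propositions.* For $j=0$, Proposition 6.1 holds with $E=0$. Assume it for j. We deduce Proposition 6.2 for simple kernels of level j, and then Proposition 6.1 for $j+1$. By subadditivity of rank, this proves both statements.

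**Step 1.** *If $A\in J_j$ and $\Pi_n$ are orthogonal projections of rank $O(q_n^{j-1})$, then $\|\Pi_nA_n\|_2=o(1)$.*

Apply the induction hypothesis to A. Write $A=L+S$ with $L=EA\in I_{j-1}$. Then $\operatorname{wt}L\le0$ and $\operatorname{op}S\le-j$.

Since A and L have no common constituent, $(A,L)=0$. By Proposition 5.1(iv),
$$|\langle S_n,L_n\rangle|\le\|S_n\|\,(\operatorname{rank}L_n)^{1/2}\|L_n\|_2=O(q_n^{-1/2}).$$
Hence $(L,L)=0$, and so $\operatorname{wt}L\le-1$. The claim follows from
$$\|\Pi_nA_n\|_2\le\|L_n\|_2+(\operatorname{rank}\Pi_n)^{1/2}\|S_n\|.$$

**Step 2.** *For $A,B,H\in J_j$ of compatible shapes,*
$$(A\star B,H)=(A,H\star B^*),\qquad \tau(A\star B^*)=(A,B).\tag{10}$$

For the first identity, write
$$v^jAB=A\star B+L+S,\qquad v^jHB^*=H\star B^*+L'+S',$$
with $L,L'\in I_{j-1}$ and $S,S'\in I_j\cap R_{\le-1}$. Let $\Pi_n$ be the orthogonal projection onto the sum of the images of $L_n$ and $L'_n$. It has rank $O(q_n^{j-1})$. Consider the matrix identity
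$$\langle(1-\Pi_n)v_n^jA_nB_n,\ H_n\rangle=\langle A_n,\ (1-\Pi_n)v_n^jH_nB_n^*\rangle .$$
The terms L and L′ are killed, and S and S′ contribute $o(1)$. Step 1, applied to H and A, then removes $\Pi_n$ at a cost $o(1)$. Taking means gives the first identity.

For the second, write $v^jAB^*=A\star B^*+L+S$ in the same way. Let $\Pi_n$ project onto the image of $L_n$. Then
$$\langle(1-\Pi_n)A_n,B_n\rangle=v_n^{-j}\operatorname{tr}\big((1-\Pi_n)(A\star B^*+S)_n\big).$$
Any matrix T satisfies $|\operatorname{tr}T|\le(\operatorname{rank}T)^{1/2}\|T\|_2$. So the traces of $\Pi_n(A\star B^*)_n$ and $(1-\Pi_n)S_n$ are $O(q_n^{(j-1)/2})$. By Step 1 and (9), we get $\langle A_n,B_n\rangle=\tau_n(A\star B^*)+o(1)$. Take means.

**Step 3: units.** Call a simple $D\in J_j$ on $X\times X$ a *unit* if $\tau(D)\ne0$. For simple $Z,Z'\in J_j$ on $X\times Y$, (10) gives
$$\delta_{Z,Z'}=\tau(Z'\star Z^*)=\sum_D\tau(D)\,(D,Z'\star Z^*)=\sum_D\tau(D)\,(D\star Z,Z').$$
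All factors are nonnegative integers. Hence there is a unit $D_Z$ such that
$$D_Z\star Z=Z,\qquad D\star Z=0\ \text{ for every other unit }D.\tag{11}$$

The unit $D_Z$ occurs in $Z\star Z^*$, so $c(D_Z)\ll c(Z)^2$. Up to twist, Z is a constituent of ${}^pH^{-j}(D_Z\circ Z)$. Proposition 5.1(ii) therefore gives
$$\kappa_n(Z)\ll c(Z)^3q_n^j .$$
Lemma 4.2 now proves Proposition 6.2 for simple kernels of level j.

**Step 4.** *Let $\mathcal B$ be a finite family in $I_j\cap R_{\le0}$, and let $N\ge1$. There is $E\in I_j$ of bounded size with $\operatorname{op}(1-E)\le0$ and $\operatorname{op}((1-E)B)\le-N$ for all $B\in\mathcal B$.*

Call $B\in I_j$ *t-small* if $B\in I_{j-1}+R_{\le-t}$. Given a finite family of t-small kernels, let D be the sum of the distinct units $D_Z$, where Z occurs in one of the $[v^tB]_j$. By (8) and (11), each $(1-v^jD)B$ is $(t+1)$-small.

Repeat this N times, starting from $\mathcal B$. We obtain a product P of N factors $1-v^jD$, of bounded size, such that
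$$PB=L_B+S_B,\qquad L_B\in I_{j-1},\quad\operatorname{wt}S_B\le-N .$$
Expanding P and using (7), we also get
$$P=1+L+S,\qquad L\in I_{j-1},\quad S\in I_j\cap R_{\le j}.$$
By (4), the weights of L and of the $L_B$ are at most $Nj$.

Apply the induction hypothesis, with $N+Nj$ in place of N, to $v^{-j}S$, $v^{-Nj}L$ and the $v^{-Nj}L_B$. It gives $E'\in I_{j-1}$. Define E by $1-E=(1-E')P$. Then $E\in I_j$, and the two displayed decompositions give the two required bounds.

**Step 5: Proposition 6.1 for $j+1$.** Put $m=j+1$. We may assume $N\ge(2m-1)m$. For $A\in\mathcal A$, repeated use of (7) at level $j+1$ gives
$$(AA^*)^m=L_A+S_A,\qquad L_A\in I_j\cap R_{\le0},\quad\operatorname{wt}S_A\le-(2m-1)m .$$
Apply Step 4 to the $L_A$ together with $\mathcal A\cap I_j$. The resulting E satisfies the first and third requirements. Put $P=1-E$. Then $\operatorname{op}(P(AA^*)^m)\le-(2m-1)m$.

For a positive semidefinite matrix H, Hölder's inequality gives
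$$\langle Hu,u\rangle\le\langle H^mu,u\rangle^{1/m}\|u\|_2^{2-2/m}.$$
Take $H=A_nA_n^*$ and $u=P_n^*u_0$, with $u_0$ a unit vector. Since $\|P_n\|=O(1)$, we obtain
$$\|P_nA_n\|^2=O\big(q_n^{-(2m-1)/2}\big)=o(q_n^{-j}).$$
Proposition 3.1 improves this to $\operatorname{op}(PA)\le-j-1$. This is the second requirement. ∎

## 7. Proofs of Theorems B and C

Let $d=\dim Y$, so that $K\in I_d$. We construct a decomposition
$$K=K^{[d]}+\cdots+K^{[0]},\qquad K^{[j]}\in I_j,\tag{12}$$
by descending induction on j.

Suppose the remainder still to be decomposed lies in $I_j$, and let A be its part of level exactly j. If $A=0$, put $K^{[j]}=0$ and $\rho_j=-\infty$. Otherwise let $w=\operatorname{wt}A$, apply Proposition 6.1 to $v^{-w}A$, and put
$$K^{[j]}=(1-E)A,\qquad\rho_j=w-j.$$
The new remainder lies in $I_{j-1}$.

All sizes are uniformly bounded. The weight of $K^{[j]}$ is at most w by (4). It equals w because its part of level j is A. Propositions 3.1, 6.1 and 6.2 give, for all n,
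$$\|K^{[j]}_n\|\ll q_n^{\rho_j/2},\qquad\operatorname{rank}K_n^{[j]}\ll q_n^j,\qquad\operatorname{wt}K^{[j]}=\rho_j+j.\tag{13}$$

*Proof of Theorem B.* Put $\sigma_j=\max_{i\ge j}\rho_i$, and $\sigma_j=-\infty$ for $j>d$. The terms of (12) with index below j have total rank $\ll q_n^{j-1}$. The others have total norm $\ll q_n^{\sigma_j/2}$. This proves (a).

For (b), it suffices to treat indices with $\sigma_j>\sigma_{j+1}$. Then $\sigma_j=\rho_j$. Put $T=v^{-\sigma_j}K^{[j]}$. We have
$$v^{-\sigma_j}K=T+S+L,\qquad\|S_n\|\ll q_n^{-1/2},\quad\operatorname{rank}L_n\ll q_n^{j-1},\tag{14}$$
with $L=0$ if $j=0$.

By (13), $T_n$ has bounded norm and rank $\ll q_n^j$. By (2), there is $\delta>0$ with $\|T_n\|_2^2\ge\delta q_n^j$ for a set of n of positive lower density. For these n, at least a fixed positive multiple of $q_n^j$ singular values of $T_n$ exceed a fixed positive number.

By Weyl's inequalities, adding $S_n$ moves each singular value by at most $\|S_n\|$. Adding $L_n$ shifts their indices by at most $\operatorname{rank}L_n$. This proves (b). Uniqueness follows by comparing (a) and (b). ∎

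**Lemma 7.1.** *Let $T\in I_j$ satisfy $\operatorname{op}T\le0$ and $\operatorname{wt}T\le j$. Let H be a nonempty product of factors T and $T^*$ which is a square kernel. Then*
$$\big|q_n^{-j}\operatorname{tr}H_n-\tau_n([v^{-j}H]_j)\big|\ll q_n^{-1/2}.$$
*The constant depends only on $c(T)$, the dimensions and the number of factors.*

*Proof.* We have $H\in I_j$, and $\operatorname{wt}H\le j$ by (4). Apply (9) to $v^{-j}H$. ∎

*Proof of Theorem C.* Use (14). Choose C at least the constant of Theorem B, and large enough that $\|T_n\|+\|S_n\|\le C$ and $\operatorname{rank}T_n\le Cq_n^j$. Weyl's inequalities give
$$\Big|\sum_{i\le Cq_n^j}t_{i,n}^{2m}-\operatorname{tr}(T_nT_n^*)^m\Big|\ll_m q_n^{j-1/2}.$$
Lemma 7.1 now gives (1).

The measures $q_n^{-j}\sum_{i\le Cq_n^j}\delta_{t_{i,n}}$ on $[0,C]$ have mass at most C. By (1), the Cesàro means of their moments of order $2m$ converge to integers. Even polynomials without constant term are dense among continuous functions on $[0,C]$ vanishing at 0. So the Cesàro means converge on $(0,C]$ to a finite measure μ. It is nonzero by Theorem B(b).

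By Theorem B(a), the truncation at C affects $O(q_n^{j-1})$ indices, and the normalized singular values with $i>Cq_n^j$ are $O(q_n^{-1/2})$. Neither affects the limit for $\varphi\in C_c(0,\infty)$. ∎

By (8), the moments are $\int t^{2m}d\mu=\tau\big((A\star A^*)^{\star m}\big)$, where $A=[v^{-j}T]_j$. Thus $(J_j,\star,\tau)$ plays the role that the representation ring of the Tannakian group, with its Haar integral, plays in [FFK].

## 8. Proofs of the corollaries

### Corollary 1

Put $e=a+b$. Let Z be the intermediate extension of $\mathcal F[e](e/2)$, a geometrically simple perverse sheaf of weight 0. Write $t_{\mathcal F}=v^e(Z+B)$, where $-B$ is the restriction of the function Z to the complement of the open set.

By geometric irreducibility, both $\|Z_n\|_2^2$ and $q_n^{-e}\|(t_{\mathcal F})_n\|_2^2$ tend to 1. Their difference is $\|B_n\|_2^2$. Hence $\operatorname{wt}B\le-1$, and B and $B^*$ lower weights by at least one.

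Let M and N be simple perverse sheaves of weight 0 on $\mathbf A^b$ and $\mathbf A^a$. The function $ZM$ has weight at most 0. The coefficient of N in it is
$$(ZM,N)=(Z,\,N\boxtimes\mathbb DM).$$
This is zero, because the geometric constituents of $N\boxtimes\mathbb DM$ are external products. So Z lowers weights by at least one, and so does $Z^*$. Apply Proposition 3.1(i) with $w=e-1$.

In the example, the complexity is bounded in terms of the degrees [SFFK, Prop. 7.5]. Under the hypothesis on g, the restrictions of the sheaf to two general vertical lines differ by a sheaf wildly ramified at infinity. Under the hypothesis on f, the sheaf is ramified along a curve that is neither horizontal nor vertical. In either case it is not an external product. ∎

### Corollary 2

We may assume that q is large. All implied constants in this proof depend only on M.

By [T, Lemma 5], extended to all characteristics in [PS], partitions as stated exist with error $O(q^{-1/4}|V_i||W_j|)$. We show that the same partitions work. Fix i and j.

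By [CDM], there are affine varieties X and Y of bounded complexity, containing $V_i$ and $W_j$, with $|V_i|\asymp q^{\dim X}$ and $|W_j|\asymp q^{\dim Y}$. Also $d_{ij}=\delta+O(q^{-1/2})$ for a rational number δ of bounded height. Put
$$e=\dim X+\dim Y,\qquad K_1=(1_E-\delta)\,1_{V_i\times W_j}.$$

By Kiefe's theorem [Ki], a definable set is a Boolean combination of sets $\{z:\exists t\ P(z,t)=0\}$. Where $P(z,\cdot)$ is not identically zero, the indicator of such a set is a polynomial in the number of roots of $P(z,\cdot)$. A product of fibre-counting functions counts the fibres of a fibre product.

Therefore $K_1$ is a linear combination of boundedly many fibre-counting functions of quasi-finite maps to $X\times Y$. The maps have bounded complexity, and the coefficients are rationals of bounded height. The same combination over $k_n$ defines $K_n$. This gives an element of $R\otimes\mathbf Q$ of bounded size.

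The number $\operatorname{tr}(K_nK_n^*)^2$ is a similar combination of point counts of varieties quasi-finite over $X^2\times Y^2$. By Lang–Weil,
$$\operatorname{tr}(K_nK_n^*)^2=\big(\theta_n+O(q_n^{-1/2})\big)q_n^{2e}.$$
Here $\theta_n$ is a rational number of bounded denominator and is periodic in n, say with period N.

On the other hand,
$$\operatorname{tr}(K_1K_1^*)^2=\sum_{x',y'}K_1(x',y')\sum_{x,y}K_1(x,y)K_1(x,y')K_1(x',y).$$
The last two factors each take at most two nonzero values. Applying the known regularity estimate to their level sets bounds the whole sum by $O(q^{2e-1/4})$. Since q is large, $\theta_1=0$. Hence $\|K_n\|=o(q_n^{e/2})$ along $n\equiv1\pmod N$.

The indicator of this progression is $N^{-1}\sum_{\zeta^N=1}\zeta^{n-1}$. Multiplying by it does not increase the size, whatever N is. Proposition 3.1(ii) gives $\|K_1\|=O(q^{(e-1)/2})$.

Apply this bound to $1_A$ and $1_B$. Replacing δ by $d_{ij}$ costs $O(q^{-1/2}|A||B|)$, which is within the stated error. ∎

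### Corollary 3

Apply Theorem A, with $w=2r-1$, to
$$K_n(x,y)=1_V(xy^{-1})-q_n^{r-\dim G}.$$
We must show that $\|K_n\|=o(q_n^r)$. On constant functions this follows from Lang–Weil. For nontrivial representations we use the usual quasirandomness argument [G].

The subgroup generated by $VV^{-1}$ is closed and is a finite product of copies of $VV^{-1}$. By hypothesis it is G. So the alternating product map $V^{2m}\to G$ is dominant for some m.

Put $\nu=q_n^{-r}1_{V(k_n)}$ and $\check\nu(g)=\nu(g^{-1})$. Write $(\nu*\check\nu)^{*m}=\nu_1+\nu_2$, where $\nu_1$ is the restriction to a dense open set over which the fibres have the generic dimension. Then $\nu_1=O(q_n^{-\dim G})$ pointwise, and $\nu_2$ has mass $O(q_n^{-1})$.

Plancherel's formula gives $\dim\pi\cdot\|\pi(\nu_1)\|^2=O(1)$ for every irreducible representation π of $G(k_n)$. The least dimension of a nontrivial π tends to infinity with n [LS]. Hence $\|\pi(\nu)\|^{2m}=o(1)$, uniformly over nontrivial π. ∎

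### Corollary 4

(i) Pull M back along $(x,y)\mapsto x^{-1}y$ and shift by d. This gives a perverse sheaf on $G\times G$. Cut G into pieces $G_a$ immersed in affine space, as in §2. Restrict the sheaf to $G_a\times G_a$ and extend it by zero. The resulting complex $N_a$ lies in perverse degrees $\le0$, so $|N_a|_q\ll c(M)$.

Let $\mathfrak L(x)=x^{-1}F(x)$ be the Lang isogeny. Then $\operatorname{Sh}_qN_a=R\Gamma_c(G_a,\mathfrak L^*M)[d]$. Lemma 4.1 and excision give
$$\dim H^i_c(G_{\bar k},\mathfrak L^*M)\ll c(M)\,q^{d-i}.$$
Finally, $\mathfrak L_*\mathfrak L^*M=\bigoplus_\chi M\otimes\mathcal L_\chi$.

(ii) Fix one member of the sequence, and let $K(x,y)=t_M(xy^{-1})$. The matrix $K_n$ is normal. Its eigenvalues are the sums $S(\chi)=\sum_x t_M(x)\chi(x)$ over $G(k_n)$.

Its rank and its squared Hilbert–Schmidt norm are $O(q_n^d)$. Theorem B(b) gives $\sigma_{d+1}=-\infty$ and $\sigma_d\le0$. So (12) reads $K=T+L$, where T satisfies Lemma 7.1 with $j=d$, and $\operatorname{rank}L_n\ll q_n^{d-1}$.

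Choose a uniform C exceeding r and all $\|T_n\|$. At most $\operatorname{rank}L_n$ eigenvalues have modulus greater than C. Replacing them by zero gives a bounded matrix that differs from $T_n$ by rank $\ll q_n^{d-1}$. By Lemma 7.1, for $a+b\ge1$,
$$q_n^{-d}\sum_{|S(\chi)|\le C}S(\chi)^a\,\overline{S(\chi)}^{\,b}=\sum_\alpha e_\alpha\alpha^n+O(q_n^{-1/2}).$$
Here $|\alpha|=1$, and the implied constant is uniform for given a and b.

By [FFK, Th. 4.15], the left side tends to the corresponding Haar moment as $n\to\infty$. A convergent sequence $\sum e_\alpha\alpha^n$ with $|\alpha|=1$ is constant. So the main term equals the Haar moment already for $n=1$.

Now let $q\to\infty$ along the sequence. Since $|G(k)|\sim q^d$ and the discarded characters have proportion $O(1/q)$, convergence of all moments proves the claim. ∎
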